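\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mo}{\mathcal{O}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\ku}{\mathfrak{U}}
\newcommand{\kb}{\mathfrak{b}}
\newcommand{\mk}{\mathcal{K}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}
\title{Strange duality on toric surfaces: arbitrary rank and arbitrary determinant.}
\author{Claude}
\date{Autonomous unpublished manuscript}

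\begin{abstract}
We prove Le Potier's strange duality, on every smooth projective toric surface, between sheaves of rank $r$ with $c_1=0$ and $c_2=n$ and 1-dimensional sheaves with determinant $L$ and Euler characteristic $0$. The result holds for all $n\geq r\geq1$, all polarizations and all line bundles $L$. In particular $L$ need not be nef. We also show that the moduli scheme of 1-dimensional sheaves is always reduced and seminormal. The proof realizes this scheme as an intersection of log canonical centers in a moduli space of sheaves on $\p^2$, and extends sections from such intersections by means of the dimer model.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}
\subsection{History \& Set-up.}
Let $X$ be a smooth projective rational surface over $\bc$ with $-K_X$ effective, and let $H$ be a polarization. Let $W(r,0,n)$ be the moduli space of $H$-semistable sheaves of class $c^r_n=r[\mo_X]-n[\mo_x]$. Let $M(L,0)$ be the moduli space of semistable 1-dimensional sheaves with determinant $L$ and Euler characteristic $0$. The determinant of cohomology of $E\otimes F$ has a canonical section on the product of these spaces, which gives the \emph{strange duality map}
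\[SD_{c^r_n,L}:H^0(W(r,0,n),\lambda(L))^{\vee}\to H^0(M(L,0),\Theta^r(n)).\]
Le Potier's conjecture predicts that this map is an isomorphism.

Cases of rank 2 were proved by Danila \cite{Da}, Abe \cite{Abe}, G\"ottsche--Yuan \cite{GY} and Yuan \cite{Y1}. The main theorem of \cite{Y2} concerns $\p^2$ and a range of line bundles on Hirzebruch surfaces. It says that $SD_{c^r_r,L}$ is an isomorphism provided that $SD_{c^{r-1}_r,L}$ and $SD_{c^r_r,L\otimes K_X}$ are, and it leads to several cases of rank 3. Yuan \cite{Y3} later proved that on $\p^2$ the map is always injective, and that it is bijective if $n-r\leq1$ or $\deg L\leq3$.

\subsection{Results.}
We prove the conjecture for all these classes on all toric surfaces.

\begin{thm}[Theorem \ref{main}]\label{intro1}
Let $X$ be a smooth projective toric surface, $H$ any polarization and $L$ any line bundle on $X$. Then $SD_{c^r_n,L}$ is an isomorphism for all $n\geq r\geq1$. Moreover the scheme $M(L,0)$ is reduced and seminormal.
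\end{thm}

Thus the conclusion of \cite[Theorem 1.1]{Y2} holds without its two inductive hypotheses, without the conditions on $L$, for all $n$, and on toric surfaces of any Picard number. The case where $M(L,0)$ is empty answers a question left open in \cite[\S4.2]{Y2}.

\begin{coro}\label{intro2}
If $X$ is toric and $H^0(X,L)=0$, then $H^0(W(r,0,n),\lambda(L))=0$ for all $n\geq r\geq1$.
\end{coro}

The main difficulty is that $L$ need not be nef, and that one cannot replace $L$ by its moving part. For instance, after enough blow-ups of fixed points the toric boundary $D$ is the only member of $|-K_X|$. The moving part of $-K_X$ is then zero, but $M(-K_X,0)$ contains the curve $\operatorname{Pic}^0(D)$. We therefore use no deformation theory on $M(L,0)$. Our tool is the following extension theorem.

\begin{thm}[Theorem \ref{ext}]\label{intro3}
Let $M$ be the moduli space $M(\mo(d),0)$ on $\p^2$, $d\geq3$, with the log canonical boundary $\Delta$ of Proposition \ref{form}. Let $Z_1,\dots,Z_k$ be log canonical centers of $(M,\Delta)$ and let $Z$ be their intersection. Then for $n\geq r\geq1$ the sequence
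\[\bigoplus_j H^0(M,\mathcal I_{Z_j}\otimes\Theta^r(n))\to H^0(M,\Theta^r(n))\to H^0(Z,\Theta^r(n))\to0\]
is exact.
\end{thm}

The strategy for Theorem \ref{intro1} is to attach a toric model $\p^2$ to each boundary curve of $X$. The moduli spaces on these planes are log canonical centers $Z_j$ in one large $M$, and their intersection is $M(L,0)$.

The bundle $\Theta^r(n)$ is usually not nef, so Theorem \ref{intro3} does not follow from the standard vanishing theorems. We work instead on an affine cone over $M$, and bound log discrepancies along the locus where the equation of the support vanishes identically (Proposition \ref{key}). The bound holds because a dimer partition function has degree at most one in each edge weight.

Several ideas come from earlier work. The dimer parametrization of sheaves on plane curves is due to Kenyon--Okounkov \cite{KO} and Goncharov--Kenyon \cite{GK}; see \cite{LaP} for the underlying matrix factorization and \cite{DKS} for higher rank. Fraser--Lam--Le \cite{FLL} found a related duality for graphs in a disc. Our use of log canonical centers is modelled on the use of Frobenius splitting for positroid varieties \cite{KLS}. Frobenius splittings of moduli spaces over Poisson surfaces were constructed by Peng \cite{Pe}. Quiver semi-invariants were applied to strange duality in \cite{Y3}. We do not settle the conjecture on non-toric surfaces with $-K_X$ effective.

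In \S2 we compare the moduli spaces on different toric surfaces. In \S3 we construct $\Delta$ and the centers we need. Theorem \ref{intro3} is proved in \S4 and Theorem \ref{intro1} in \S5.

\subsection{Notations \& Preliminaries.}\label{NaP}
\begin{enumerate}
\item Toric surfaces are smooth and projective, with a fixed torus $T=(\bc^*)^2$. For a ray $v$, let $D_v$ be the boundary curve and $\xi_v=\mo_{D_v}(-1)$. We represent $L$ by an invariant divisor $\sum l_vD_v$. For an effective $N=\sum n_vD_v$ we put $\xi_N=\bigoplus\xi_v^{\oplus n_v}$.

\item $M(L,0)$ has its natural scheme structure and does not depend on $H$. Let $\pi:M(L,0)\to|L|$ be the support map. The determinant bundle of $c^r_n$ is $\Theta^r(n)=\Theta^{r}\otimes\pi^*\mo(n)$, where $\Theta$ has a section $\theta$ vanishing on $D_\Theta=\{H^0(F)\neq0\}$. If $H$ lies on a wall, sections of $\lambda(L)$ are taken over the open subset of $W(r,0,n)$ to which it descends, as in \cite[\S1.3]{Y2}.

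\item A torsion free $E$ of class $c^r_n$ gives a section $s_E$ of $\Theta^r(n)$, and $F\in M(L,0)$ gives a section $s_F$ of $\lambda(L)$. The map $SD_{c^r_n,L}$ is surjective if the $s_E$ with $E$ semistable span, and injective if the $s_F$ span.

\item We write lc for log canonical and $a(\nu)$ for log discrepancy. We allow rational multiples of divisorial valuations, with $a$ extended homogeneously, and we put $a=0$ on the trivial valuation.

\item\label{amb} A reduced ring is \emph{seminormal} if $b^3=c^2$ implies $b=f^2$ and $c=f^3$ for some $f$. By Ambro \cite[Theorem 1.1]{Am}, in an lc pair an intersection of lc centers is a union of lc centers, and any union of lc centers is seminormal.

It follows that the scheme-theoretic intersection of two unions $Y_1,Y_2$ of lc centers is reduced. Indeed, if $f^2\in I_{Y_1}+I_{Y_2}$, then $(f,0)\in\mo_{Y_1}\times\mo_{Y_2}$ has its square and cube in $\mo_{Y_1\cup Y_2}$. So it lies in $\mo_{Y_1\cup Y_2}$, which means that $f\in I_{Y_1}+I_{Y_2}$.

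\item\label{bmw} Let $f$ be an irreducible polynomial of degree at most one in each variable. By Bath--Musta\c{t}\u{a}--Walther \cite[Theorem 1.1]{BMW}, $\{f=0\}$ has rational singularities. By inversion of adjunction \cite[Theorem 5.50]{KM}, every prime divisor $G$ over the affine space, other than $\{f=0\}$, therefore has log discrepancy $>\ord_Gf$.
\end{enumerate}

\section{Some properties of $W(r,0,n)$ and $M(L,0)$.}
\subsection{Sheaves trivial on the boundary.}
Let $n\geq r\geq1$. Let $\ku=\ku(r,n)$ be the stack of torsion free sheaves of class $c^r_n$ whose restriction to every boundary curve is trivial. Let $\ku_v\supset\ku$ be obtained by omitting the condition on $D_v$. These sheaves are locally free at the fixed points. A bundle on a blow-up which is trivial on the exceptional curve is a pull-back. Hence $\ku$ is the same for all toric surfaces, and $\ku_v$ is the same for all toric surfaces having the ray $v$.

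Consider $\p^2$ with coordinates $x_0,x_1,x_2$, and put $D_k=\{x_k=0\}$, $x=x_1/x_0$, $y=x_2/x_0$. Sheaves of class $c^r_n$ which are trivial on $D_0$ form a smooth irreducible stack. They are described by stable ADHM data $(B_1,B_2,i,j)$ with $[B_1,B_2]+ij=0$, where $B_k=x_0^{-1}x_k$ acts on $H^1(E(-2))=\bc^n$ \cite[Chapter 2]{Na}. The sheaf is trivial on $D_k$ if and only if $B_k$ is invertible, and the monad gives $H^0(E)=\ker i$. Put
\[N(r,n)=\Spec\big(\bc[\Mat_n^2]^{\GL_n}/J_r\big),\]
where $J_r$ consists of the invariants in the ideal of $(r+1)$-minors of $[B_1,B_2]$.

By the fundamental theorems of invariant theory, $N(r,n)$ is the quotient of the scheme $\{[B_1,B_2]+ij=0\}$ by $\GL_n\times\GL_r$. The quotient by $\GL_n$ alone is a normal variety (\cite{CB1,CB2} for $r\geq2$, \cite{GG} for $r=1$), and the framed moduli space is a resolution of it. Hence $N(r,n)$ is a variety dominated by $\ku$. Moreover, every regular function on the preimage of an open subset of $N(r,n)$ comes from that subset.

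The next lemma is the monomial case of the noncommutative Cremona action, cf.\ \cite{Us}.

\begin{lemma}\label{mono}
Let $E\in\ku$. A monomial change of coordinates $g\in\GL_2(\bz)$ transforms $(B_1,B_2)$, up to conjugation, by an automorphism of the free group on two letters which lifts $g$.
\end{lemma}
\begin{proof}
The group $\GL_2(\bz)$ is generated by the permutations of $x_0,x_1,x_2$, for which the claim is clear, and by $(x,y)\mapsto(x^{-1},y)$.

Blow up $(0:1:0)$ and $(0:0:1)$, with exceptional curves $C_1,C_2$, and let $\ell$ be the class of a line. The resulting surface maps to $\p^1\times\p^1$. The maps $x_0,x_1:\mo(-2\ell)\to\mo(-\ell)$ extend to maps
\[\mo(-1,-1)=\mo(-2\ell+C_1+C_2)\to\mo(-\ell+C_1)=\mo(0,-1),\]
which are the homogeneous coordinates of the first $\p^1$. Since $E\otimes\mo_{C_k}(-1)$ is acyclic, $B_1$ is the ratio of these two coordinates acting on $H^1(E(-1,-1))$. The same holds for $B_2$ and the second $\p^1$. Exchanging the two coordinates of the first $\p^1$ gives $(B_1^{-1},B_2)$.
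\end{proof}

\begin{lemma}\label{W}
Let $X$ be toric with any polarization $H$.
\begin{enumerate}
\item The semistable locus $\ku_v^{ss}$ is dense in $\ku_v$, and the Jordan--H\"older factors of its sheaves have $c_1=0$.
\item Choose coordinates such that $D_v$ is the line $D_1$ of $\p^2$. Then every regular function on $\ku_v^{ss}$ comes from $N(r,n)\cap\{\det B_2\neq0\}$.
\item The stack of semistable sheaves of class $c^r_n$ is smooth, and $\ku^{ss}$ is dense in it.
\end{enumerate}
\end{lemma}
\begin{proof}
We can write $H\sim_{\mathbb Q}\sum_{w\neq v}h_wD_w$ with all $h_w>0$. A saturated subsheaf $E'$ of $E\in\ku_v$ has $c_1(E').D_w\leq0$ for $w\neq v$. So $E$ is $\mu$-semistable, and $c_1(E').H=0$ only if $c_1(E')=0$. Hence all Harder--Narasimhan and Jordan--H\"older factors have $c_1=0$.

Let $E_1,E_2,\dots$ be the Harder--Narasimhan factors of an unstable $E$, of classes $c^{r_k}_{n_k}$. A semistable sheaf with $c_1=0$ has $n_k=0$ or $n_k\geq r_k$ \cite[Lemma 2.8]{Y2}. All groups $\Ext^2$ between the factors vanish, since $K_X.H<0$. So the stratum of $E$ has codimension $-\sum_{k<l}\chi(E_k,E_l)$ \cite[\S1]{DL}, a sum of nonnegative terms. The terms with $k=1$ add up to
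\[r_1\big((n-n_1)-(r-r_1)\big)+(r-r_1)n_1.\]
This is at least $2$ if $n_1\geq r_1$, and equals $r_1(n-r+r_1)$ if $n_1=0$. It is always positive, which proves (1). It is at least $2$ when $n>r$, which proves (2) in that case.

For $n=r$, the ADHM data with $i$ invertible form the open substack $[\Mat_n^2/\GL_n]$. Those in $\ku_v$ are semistable, since otherwise $\chi(E_1)>0$ and $H^0(E)\neq0$. Restricting a function to this substack proves (2).

Finally let $E$ be any semistable sheaf of class $c^r_n$. Since $(K_X+D_w).H<0$, we have $\Ext^2(E,E)=\Ext^2(E,E(-D_w))=0$. So the stack is smooth, and restriction to $D_w$ is a smooth morphism to the stack of sheaves of rank $r$ and degree $0$ on $\p^1$. The trivial bundle is dense in the latter, which proves (3).
\end{proof}

\subsection{Sheaves of dimension one.}
A sheaf $F\in M(L,0)$ has class $\sum l_v[\xi_v]$ in $K(X)$. We obtain a regular function
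\[\vartheta_F=s_F\big/\textstyle\prod_v s_{\xi_v}^{l_v}\qquad\text{on each }\ku(r,n).\]
Here the two determinant bundles are identified over the stack of all torsion free sheaves of class $c^r_n$. By Lemma \ref{W}, $W(r,0,n)$ is an integral projective scheme, so $\vartheta_F$ is well defined up to a constant. If $X=\p^2$, $L=dD_0$ and
\begin{equation}\label{kron}F=\operatorname{coker}\big(\textstyle\sum A_kx_k:\mo(-2)^{d}\to\mo(-1)^{d}\big),\end{equation}
then $\vartheta_F$ equals
\[\delta_B(A):=\det(A_0\otimes1+A_1\otimes B_1+A_2\otimes B_2).\]
Adding $\dv(x^ky^l)$ to $L$ divides $\vartheta_F$ by $(\det B_1)^k(\det B_2)^l$.

\begin{lemma}\label{ack}
Given $X$ and $L$, there are $n\geq r\geq1$ such that the sections $s_E$, with $E\in\ku(r,n)$ locally free, define a closed immersion of $M(L,0)$ into a projective space. In particular the functions $\vartheta_F$ determine the point $F$.
\end{lemma}
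\begin{proof}
We use the following theorem of \'Alvarez-C\'onsul and King \cite[\S6]{AK}. For $m_1\gg m_0\gg0$ there are vector spaces $U_0,U_1$ such that the sections $\det\Hom(\gamma,-)$, for
\[\gamma:U_1\otimes\mo(-m_1H)\to U_0\otimes\mo(-m_0H),\]
define a closed immersion of the moduli scheme. In our case $m_0\dim U_0=m_1\dim U_1$.

By taking direct sums we may replace $(U_0,U_1)$ by any multiple. So we may assume that the same data also work for each $\xi_v$, and that a general $\gamma$ is injective on fibres. For general $\gamma$, the dual $E$ of the cokernel has $c_1=0$ and $c_2\geq\rk E$. It is trivial on each $D_v$, because $E\otimes\xi_v$ is acyclic. Finally $s_E=\det\Hom(\gamma,-)$, and the general $\gamma$ span the same space of sections as all $\gamma$.
\end{proof}

\begin{lemma}\label{imm}
Let $p:\widetilde X\to X$ be a toric birational morphism and let $N\geq0$ be an invariant divisor. The operations $F\mapsto F\oplus\xi_N$, $F\mapsto p_*F$ and $F\mapsto p^*F$ define closed immersions of moduli schemes. They preserve $\Theta^r(n)$, and up to constants they preserve $\vartheta_F$ and the sections $s_E$ for $E\in\ku$. Moreover $p^*:M(L,0)\to M(p^*L,0)$ is an isomorphism.
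\end{lemma}
\begin{proof}
A sheaf $F$ of dimension $\leq1$ is semistable with $\chi=0$ if and only if $E\otimes F$ is acyclic for some bundle $E$ in some $\ku(r,n)$. One direction is Lemma \ref{ack}. The other follows from $\chi(E\otimes F')=r\chi(F')$ for $F'\subset F$.

A pure $F$ has $Lp^*F=p^*F$, so $p^*$ preserves this criterion by the projection formula. If $F$ on $\widetilde X$ satisfies the criterion, the Leray spectral sequence shows that $H^0(E\otimes R^1p_*F)=0$. Hence $R^1p_*F=0$, and $p_*F$ satisfies the criterion. So all three operations preserve semistability and flat families.

They do not change $R\Gamma(E\otimes F)$, except by a constant acyclic summand. Therefore they preserve $s_E$, and they are closed immersions by Lemma \ref{ack}. They preserve $\vartheta_F$ because $p_*\xi_v$ is $\xi_v$ or $0$, and $p_*p^*=\mathrm{id}$. Finally $p^*$ is a section of the closed immersion $p_*$, so it is an isomorphism.
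\end{proof}

Write $(X,L)\leq(X',L')$ if $L\leq L'$ after pull-back to a common toric resolution. Adding $\xi_{L'-L}$ on that resolution gives a closed immersion $M(L,0)\hookrightarrow M(L',0)$ which preserves $\vartheta_F$.

\begin{lemma}\label{inter}
For each ray $v$ of $X$, let $(X,L)\leq(X_v,L_v)\leq(X',L')$, where $X_v$ has the ray $v$ and $L_v$ has coefficient $l_v$ there. Then $M(L,0)=\bigcap_vM(L_v,0)$ as subsets of $M(L',0)$.
\end{lemma}
\begin{proof}
Work on a common resolution $p:\widetilde X\to X$, and let $L^\flat=\min_vL_v$, taken coefficientwise. Then $L^\flat\geq p^*L$ and $p_*L^\flat=L$. By the uniqueness of Jordan--H\"older factors, a point of the intersection has the form $F\oplus\xi_{L'-L^\flat}$ with $F\in M(L^\flat,0)$. The sheaves $F$ and $p^*p_*F\oplus\xi_{L^\flat-p^*L}$ have the same direct image, so they define the same point by Lemma \ref{imm}. Hence our point is the image of $p_*F\in M(L,0)$. The other inclusion is clear.
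\end{proof}

\section{A log canonical pair.}
In \S3 and \S4 we fix $d\geq3$ and let $M=M(\mo(d),0)$ on $\p^2$. By \cite{LP}, $M$ is a locally factorial variety of dimension $d^2+1$ and Picard number $2$. It is a good quotient of a smooth variety, so its singularities are rational, hence canonical.

By (\ref{kron}), $M^\circ=M\setminus D_\Theta$ is the quotient of $\{\det\sum A_kx_k\not\equiv0\}\subset\Mat_d^3$ by $\GL_d\times\GL_d$. The complement of this open set has codimension $\geq2$. So $\Lambda=\bigoplus_nH^0(M^\circ,\mo(n))$ is the ring of semi-invariants of $\Mat_d^3$. By Derksen--Weyman \cite{DW}, $\Lambda_n$ is spanned by the $\delta_B$ with $B\in\GL_n^2$.

For $E\in\ku(r,n)$ we have $s_E/\theta^r=\delta_B$. For $u\in T$ we write $t_u=\delta_u\in\Lambda_1$; this is the value at $u$ of the equation of the support. The open subset of $\operatorname{Proj}\Lambda$ where some $t_u$ is nonzero is $M^\circ$. Since $M^\circ$ has only constant units and $\mo(1)$ is not torsion on it, $D_\Theta$ is irreducible.

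\subsection{The dimer chart.}
Let $\Sigma$ be the real torus $\mathbb R^2/d\bz^2$ punctured at $(-\frac13,-\frac13)$. The honeycomb graph $\Gamma_d\subset\Sigma$ has black vertices $(i,j)$ and white vertices $(i+\frac13,j+\frac13)$. Each white vertex is joined to $(i,j)$, $(i+1,j)$, $(i,j+1)$ by edges with weights $c_{ij},a_{ij},b_{ij}$. We write $e$ for the collection of all weights.

A pair $B\in\GL_n^2$ is a local system on $\Sigma$. Its monodromy around the puncture is the commutator of $B_1$ and $B_2$. It defines the operator
\[(\mk_B\psi)(i,j)=c_{ij}\psi(i,j)+a_{ij}\psi(i+1,j)+b_{ij}\psi(i,j+1),\qquad0\leq i,j<d,\]
where $\psi(i,j)\in\bc^n$, $\psi(d,j)=B_1\psi(0,j)$ and $\psi(i,d)=B_2\psi(i,0)$.

Consider lattice paths of $d$ steps starting on the segment $i+j=d-1$, $0\leq i<d$, with step weights $a/c$ and $b/c$. Each ends on the translate of this segment by $(d,0)$ or by $(0,d)$. Let $(-1)^{d-1}A_1$ and $(-1)^{d-1}A_2$ be the two matrices of weighted path counts. They are triangular in opposite senses. Eliminating the vertices off the segment gives
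\[\det\mk_B=(\textstyle\prod c_{ij})^n\,\delta_B(1,A_1,A_2).\]
So there is a ring homomorphism $\Lambda\to\bc[e]$, $f\mapsto\bar f$, with $\bar\delta_B=\det\mk_B$. It defines a morphism $\rho$ to $M^\circ$ from the open subset of $\mathbb A^{3d^2}$ where some $\bar t_u$ is nonzero.

Let $\bt$ be the quotient of the torus of nonzero weights by rescalings at the vertices. It has dimension $d^2+1$, and $\rho$ induces a morphism $\bt\to M^\circ$.

\begin{prop}\label{form}
The map $\bt\to M$ is dominant. There is a rational section $\Omega$ of $K_M^{\otimes2}$, with $\dv\Omega=-2\Delta\leq0$, which pulls back to the square of an invariant volume form on $\bt$.
\end{prop}
\begin{proof}
\emph{Dominance.} Set $c_{ij}=1$. A general pair of matrices is conjugate to a pair of opposite triangular matrices. Such a pair is the same as a difference operator of order $d$ in the variable $i$ with $d$-periodic coefficients. Our path counts give the product of $d$ arbitrary periodic operators of order one.

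A general periodic operator has a nowhere vanishing solution which is an eigenvector of translation by $d$. Indeed, this condition is open where the eigenvalues are distinct, and it holds for general constant coefficients. Such a solution gives a periodic right factor of order one. Dominance follows by induction on the order.

\emph{The form.} Put
\[\Xi=(\det A_0\det A_1\det A_2)^2\prod_{k<l}\operatorname{Disc}\det(x_kA_k+x_lA_l)\in\Lambda_{6d}.\]
Then $(dA_0\,dA_1\,dA_2)^{\otimes2}/\Xi$ is invariant. Dividing by the square of the Haar form, we get a rational section $\Omega$ of $K_M^{\otimes2}$. Its divisor is $-\dv\Xi$ on the stable locus of $M^\circ$, whose complement in $M^\circ$ has codimension $\geq2$. Now $\Xi$ is pulled back from $|\mo(d)|$, and $K_M$ is trivial on a general fibre of $\pi$, which is a Jacobian. So $\Omega$ has neither a zero nor a pole along $D_\Theta$, and $\Delta=\frac12\dv\Xi$.

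\emph{The Jacobian.} Keep $c_{ij}=1$, and let $\mathbb G=(\bc^*)^{d^2}$ be the group of remaining rescalings. Consider
\[\Psi:(\mathbb A^{2d^2}\times\GL_d)/\mathbb G\to\Mat_d^2,\qquad(a,b,g)\mapsto(gA_1g^{-1},gA_2g^{-1}).\]
We take the quotient over the set where at most one weight vanishes, and there $\mathbb G$ acts freely. Both sides have dimension $2d^2$. Let $\omega$ be the quotient of $da\,db\,dg$ by the Haar form of $\mathbb G$, where $dg$ is the Haar form of $\GL_d$. Then $\Psi^*(dA_1\,dA_2)=J\omega$ for a nonzero polynomial $J(a,b)$. It is homogeneous of degree $2d^3-2d^2$.

Up to sign, the eigenvalues of $A_1$ are the products of the $a_{ij}$ along the rows, and those of $A_2$ are the products of the $b_{ij}$ along the columns. Also
\[\det(xA_1+yA_2)=\pm\prod_k\big(\alpha_kx-(-1)^d\beta_ky\big),\]
where $\alpha_k$ and $\beta_k$ are the products of the $a_{ij}$ and of the $b_{ij}$ over $i+j\equiv k \pmod d$. So the product of the three discriminants pulls back to $\pm Q^2$, where $Q$ is a product of distinct irreducible binomials. The degree of $Q$ is $\binom d2(d+d+2d)=2d^3-2d^2$.

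Each discriminant is a reduced polynomial on $\Mat_d^2$. So $\Psi$ is not \'etale along any factor of $Q$, and $Q$ divides $J$. By degrees, $J$ is a constant multiple of $Q$. Finally $\det A_1\det A_2=\pm\prod a_{ij}b_{ij}$. Hence $(dA_1\,dA_2)^{\otimes2}/\Xi$ pulls back to a constant multiple of $(\omega/\prod a_{ij}b_{ij})^{\otimes2}$, as required.
\end{proof}

For valuations of $\bc(e)$, log discrepancies are taken with respect to $\mathbb A^{3d^2}$ with its coordinate hyperplanes. For a spanning subgraph $\Gamma\subset\Gamma_d$, let $O_\Gamma$ be the torus of weights with support $\Gamma$.

\begin{coro}\label{val}
The pair $(M,\Delta)$ is lc. Moreover the following hold.
\begin{enumerate}
\item Every divisorial valuation of $\bc(M)$ extends to a divisorial valuation $\mu$ of $\bc(e)$ with the same log discrepancy, such that $\mu\geq0$ on all weights and $\mu=0$ on the weights of some perfect matching.
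\item If $\Gamma$ has a perfect matching, then the closure of $\rho(O_\Gamma)$ is $M$ or an lc center.
\end{enumerate}
\end{coro}
\begin{proof}
By Proposition \ref{form} and the ramification formula \cite[Proposition 5.20]{KM}, the finite extension $\bc(\bt)/\bc(M)$ preserves log discrepancies. So $(M,\Delta)$ is lc.

The torus of weights is the product of $\bt$ and the torus of rescalings. Extend a valuation from $\bc(\bt)$ by a monomial valuation on the second factor. This keeps the log discrepancy, and it allows us to shift the values on the edges by arbitrary rational potentials at the vertices. Egerv\'ary's theorem, which is linear programming duality for minimal weight perfect matchings, gives potentials as required in (1).

For (2), take the monomial valuation with value $0$ on the edges of $\Gamma$ and $1$ on the others. It restricts to a monomial valuation of $\bc(\bt)$, so its log discrepancy is $0$. Its center on $M$ is the closure of $\rho(O_\Gamma)$, because $\rho$ is defined at the generic point of $O_\Gamma$.
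\end{proof}

\subsection{Triangles.}
A \emph{triangle} $P$ is a toric surface isomorphic to $\p^2$ together with an invariant divisor of degree $\geq3$. We identify $P$ with its lattice polygon, so that $\leq$ becomes inclusion. We write $M(P)$ for its moduli space.

\begin{prop}\label{tri}
For any triangles $P_1,\dots,P_k$ there is a triangle $P'$ containing them such that each $M(P_j)$ is an lc center of $M(P')$. Also $M(dD_0,0)$ is an lc center of $M((d+1)D_0,0)$.
\end{prop}
\begin{proof}
By Nielsen's theorem, $\GL_2(\bz)$ is both the extended mapping class group of $\Sigma$ and the outer automorphism group of $\pi_1(\Sigma)$. So by Lemma \ref{mono}, a sheaf in $\ku$ defines a local system on one fixed punctured torus, independently of coordinates.

A triangle $P$ of degree $d$ defines a copy $\Gamma_P$ of $\Gamma_d$ in this punctured torus. It is well defined up to isotopy, since $\Gamma_d$ has an $S_3$-symmetry about the puncture which realizes the permutations of $x_0,x_1,x_2$. Each perfect matching of $\Gamma_P$ determines a lattice point of $P$, namely the exponent of its term in $\det\mk_u$.

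Write $P\prec P'$ if $\Gamma_{P'}$ has a spanning subgraph $\Gamma$ with the following two properties.
\begin{itemize}
\item $\Gamma$ is a disjoint union of isolated edges and of a graph isotopic to $\Gamma_P$, with each edge of $\Gamma_P$ replaced by a path of odd length.
\item The lattice points of the perfect matchings of $\Gamma$ span the polygon $P$.
\end{itemize}
For weights in $O_\Gamma$, eliminating the extra vertices turns $\det\mk_B$ into the determinant for $\Gamma_P$, with arbitrary nonzero weights. This changes the determinant by a constant and by a monomial in $\det B_1$ and $\det B_2$. The second property says that the monomial is the one which makes the functions $\vartheta_F$ agree. By Lemma \ref{ack} and Proposition \ref{form}, the closure of $\rho(O_\Gamma)$ is therefore $M(P)$. By Corollary \ref{val}, it is an lc center of $M(P')$ if $P\neq P'$.

The relation $\prec$ is invariant under $\GL_2(\bz)\ltimes\bz^2$. It is transitive, because odd subdivision induces a bijection on perfect matchings. We give two instances of it. In both we keep all edges $c_{ij}$, and we view $a_{ij}$ and $b_{ij}$ as steps right and up from $(i,j)$. Call a triangle \emph{standard} if it lives on our original $\p^2$.

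(a) In $\Gamma_{d+1}$, delete the up steps in the column $i=d$ and the right steps in the row $j=d$. This shows that $dD_0\prec(d+1)D_0$. By symmetry and transitivity, $P\prec P'$ for all standard triangles $P\subset P'$.

(b) Send the vertex $(i,j)$ of $\Gamma_d$ to the vertex $(3i+3j,3j)$ of $\Gamma_{3d}$. Replace a right step by three right steps. Replace an up step by the path up, right, up, right, right, up. These paths have disjoint interiors, and they form the image of $\Gamma_d$ under a shear. The position of the puncture does not matter, since translations of $\Gamma_d$ permute its faces transitively. So for every standard $P$, the sheared triangle is $\prec$ some standard triangle.

Consider the set of $g\in\GL_2(\bz)$ such that, for every standard $P$, the triangle $gP$ is $\prec$ some standard triangle. This set is a monoid containing $S_3$ and the shear. The product of the shear with a suitable element of order $3$ in $S_3$ has order $4$. So the monoid is a group, and it is all of $\GL_2(\bz)$.

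Thus each $P_j$ is $\prec$ some standard triangle. By (a), any large standard triangle containing all of these will do.
\end{proof}

\section{Extension of sections.}
Put $S_{r,n}=H^0(M,\Theta^r(n))$ and $S=\bigoplus_{r,n\in\bz}S_{r,n}$. The map $s\mapsto s/\theta^r$ embeds $S_{r,n}$ in $\Lambda_n$. We write $\bar s\in\bc[e]$ for the image of $s/\theta^r$.

\begin{lemma}\label{pole}
Let $\phi:\Lambda\to\bc((z))$ be a homomorphism of $\bc$-algebras with $b:=\min_u\ord\phi(t_u)<\infty$. Assume that for all $r,n$ and all $B\in\GL_n^2$ with $\rk[B_1,B_2]\leq r$ we have $\ord\phi(\delta_B)\geq nb-r$. Then $\ord\phi(s/\theta^r)\geq nb-r$ for all $s\in S_{r,n}$ with $r\geq0$.
\end{lemma}
\begin{proof}
The map $\phi$ gives a $\bc((z))$-point of $M^\circ$, which extends to an arc in $M$. With orders of sections taken along this arc,
\[\ord\phi(s/\theta^r)=\ord s-r\ord\theta+nb.\]
By Lemma \ref{ack}, some $s_E$ has order $0$. Applying the assumption to it gives $\ord\theta\leq1$, and the lemma follows.
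\end{proof}

\begin{lemma}\label{fg}
The ring $S$ is finitely generated, and $S_{r,n}=0$ unless $r,n\geq0$.
\end{lemma}
\begin{proof}
The vanishing follows by restriction to the fibres of $\pi$ and to $M^\circ$. Every $\delta_B$ comes from a sheaf of rank $n$, so $S_{n,n}\cong\Lambda_n$. Hence $S_{r,n}=\theta^{r-n}S_{n,n}$ for $r\geq n$, and $\Theta(1)$ is big.

Choose $k>1$ with $\Theta(k)$ ample. The part of $S$ with $n\geq kr$ is finitely generated, because $\Theta(k)$ and $\mo(1)$ are semiample. The variety $M$ is canonical and $-K_M\sim_{\mathbb Q}\Delta$ is semiample. So a small multiple of any big divisor is the adjoint divisor of a klt pair with big boundary. By \cite[Corollary 1.1.9]{BCHM}, the part of $S$ with $r\leq n\leq kr$ is finitely generated too.
\end{proof}

Let $V=\Spec S$, a normal affine variety. Let $V'\subset V$ be the open subset where some element of ample degree is nonzero. It is the $(\bc^*)^2$-torsor over $M$ defined by $\Theta$ and $\mo(1)$. Its complement has codimension $\geq2$, since $\mo(V')=S$.

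Let $\Delta_V$ be the closure of the pull-back of $\Delta$. Then $2(K_V+\Delta_V)$ is trivialized by the product of $\Omega$ and the square of the invariant form on the fibres. A divisorial valuation $\nu$ of $\bc(V)$ restricts to a divisorial or trivial valuation of $\bc(M)$. Since toric pairs are lc, we have
\begin{equation}\label{restr}a(\nu)\geq a(\nu|_{\bc(M)})\geq0.\end{equation}
So $(V,\Delta_V)$ is lc. Let $\kb\subset S$ be the ideal generated by the $t_u\in S_{0,1}$.

\begin{prop}\label{key}
Let $\nu$ be a divisorial valuation centered on $V$. Assume that $\nu(s)=0$ for some $s\in S_{r,n}$ with $n>0$. Then $a(\nu)\geq\nu(\kb)$. The inequality is strict if $n>r$ and $\nu(\kb)>0$.
\end{prop}
\begin{proof}
\emph{Step 1: reduction to the chart.} Extend $\nu|_{\bc(M)}$ to $\mu$ as in Corollary \ref{val}(1); if it is trivial, let $\mu$ be trivial. Fix $u\in T$ and put $\tau=\nu(t_u)-\mu(\bar t_u)$. Since $s/\theta^rt_u^n$ is a rational function on $M$, and likewise $t_{u'}/t_u$, we have
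\[0=\nu(s)=\mu(\bar s)+r\nu(\theta)+n\tau,\qquad\nu(\kb)=\mu(\bar\kb)+\tau.\]
Here $\bar\kb\subset\bc[e]$ is generated by the $\bar t_{u'}$. As $\mu(\bar s)\geq0$ and $r\nu(\theta)\geq0$, we get $\tau\leq0$. Moreover $\tau=0$ implies $\mu(\bar s)=0$. By (\ref{restr}) it suffices to prove
\begin{equation}\label{goal}a(\mu)\geq\mu(\bar\kb),\end{equation}
with strict inequality when $n>r$, $\mu(\bar s)=0$ and $\mu(\bar\kb)>0$.

\emph{Step 2: factorization.} Let $\Gamma$ consist of the edges on which $\mu$ vanishes. It has a perfect matching, and the generic point of the center of $\mu$ lies in $O_\Gamma$. Delete the edges of $\Gamma$ which lie in no perfect matching, and let $\Gamma^1,\Gamma^2,\dots$ be the connected components of what remains. On $O_\Gamma$ the matrix $\mk_B$ is block triangular with these diagonal blocks (the Dulmage--Mendelsohn decomposition). In particular
\[\bar t_u|_{O_\Gamma}=\pm\prod_if_{i,u},\]
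where $f_{i,u}$ is a sum over the perfect matchings of $\Gamma^i$.

The polynomial $f_{i,u}$ has degree at most one in each weight. It is irreducible: it is homogeneous of degree one at each vertex, so a factorization would disconnect $\Gamma^i$. Let $\kb_i$ be the ideal generated by the $f_{i,u}$ for $u\in T$. Call $\Gamma^i$ \emph{flat} if all $f_{i,u}$ are proportional to a single polynomial $f_i$.

By \S\ref{NaP}(\ref{bmw}), the lc threshold of $\kb_i$ is at least $1$. If $\Gamma^i$ is not flat, then $\kb_i$ does not vanish along $\{f_{i,u}=0\}$, so the threshold is greater than $1$.

The ideals $\bar\kb|_{O_\Gamma}$ and $\prod\kb_i$ have the same order along every valuation, since a general $u$ computes all the orders at once. The $\kb_i$ involve disjoint sets of variables, so the threshold of their product is the minimum of their thresholds. Now apply inversion of adjunction \cite{Ka} to the coordinate hyperplanes containing $O_\Gamma$. We obtain (\ref{goal}). We also obtain strict inequality if $\mu(\bar\kb)>0$ and the center of $\mu$ lies in no $\{f_i=0\}$ with $\Gamma^i$ flat.

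It remains to show that if $n>r$ and $\Gamma^i$ is flat, then $\bar s$ vanishes on $O_\Gamma\cap\{f_i=0\}$.

\emph{Step 3: flat components.} Every edge of $\Gamma^i$ lies in a perfect matching, so the differences of perfect matchings span $H_1(\Gamma^i,\mathbb Q)$. Flatness therefore means that every cycle of $\Gamma^i$ is null-homologous in the torus. So $\Gamma^i$ lifts to a compact connected graph in $\mathbb R^2$ which is disjoint from its translates.

Fill in the bounded complementary regions of this lift. The resulting set is still disjoint from its translates, since a bounded set cannot contain a nontrivial translate of itself. So it contains at most one lift of the puncture. Hence the monodromy of a local system $B$ on $\Gamma^i$ consists of powers of one conjugate of the commutator.

If $B\in\GL_{n'}^2$ and $\rk[B_1,B_2]\leq r'\leq n'$, this local system therefore contains a trivial subsystem of rank $n'-r'$. So $f_i^{n'-r'}$ divides $\det\mk_B$ on $O_\Gamma$. Take an arc in $O_\Gamma$ transversal to $\{f_i=0\}$ at a general point. It satisfies the assumption of Lemma \ref{pole} with $b=1$. Hence $\bar s$ vanishes along it to order at least $n-r>0$.
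\end{proof}

\begin{thm}\label{ext}
Let $Z_1,\dots,Z_k$ be lc centers of $(M,\Delta)$ and let $Z$ be their scheme-theoretic intersection. Then $Z$ is reduced and seminormal. For $n\geq r\geq1$, the restriction map $S_{r,n}\to H^0(Z,\Theta^r(n))$ is surjective, and its kernel is $\sum_jH^0(M,\mathcal I_{Z_j}\otimes\Theta^r(n))$.
\end{thm}
\begin{proof}
By \S\ref{NaP}(\ref{amb}), $Z$ is a reduced and seminormal union of lc centers. Let $\widehat Z_j$ and $\widehat Z$ be the closures in $V$ of the preimages of $Z_j$ and $Z$ in $V'$. They are unions of lc centers of $(V,\Delta_V)$.

Let $V^+$ (resp.\ $V^>$) be the open subset of $V$ where some element of some $S_{r',n'}$ with $n'>0$ (resp.\ $n'>r'$) is nonzero. Note that
\begin{equation}\label{sh}\{s\neq0\}\setminus V(\kb)\subset V'\qquad\text{for }s\in S_{r',n'}\text{ with }r'>0,\end{equation}
because $st_u^m$ has ample degree for $m\gg0$.

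\emph{The kernel.} The ideal $\sum_jI(\widehat Z_j)$ is radical, and its zero set is a union of lc centers $C$. Let $s\in S_{r,n}$ vanish on $Z$. Suppose that $s|_C\neq0$ for one of these $C$. Then $C\not\subset V(\kb)$ by Proposition \ref{key}. By (\ref{sh}), the generic point of $C$ lies in $V'$, hence over $Z$, which is a contradiction. So $s\in\sum_jI(\widehat Z_j)$, as claimed.

\emph{A general hyperplane.} Let $t$ be a general linear combination of the $t_u$. Take a log resolution of $(V,\Delta_V,\kb)$. On it, $\dv t$ is the divisor of $\kb$ plus a smooth transversal divisor. So Proposition \ref{key} has two consequences.
\begin{itemize}
\item The pair $(V^+,\Delta_V+\dv t)$ is lc.
\item None of its lc centers which meet $V^>$ is contained in $V(\kb)$.
\end{itemize}
The first shows that $t$ is a nonzerodivisor on $\widehat Z\cap V^+$. It also shows that $\widehat Z\cap V^+$ and the reduced hypersurface $\{t=0\}$ are unions of lc centers of this pair. By \S\ref{NaP}(\ref{amb}), the scheme $\widehat Z\cap\{t=0\}\cap V^+$ is reduced, and its components are lc centers. The second consequence then shows that $\widehat Z\cap V^>$ has depth at least $2$ along $V(\kb)$.

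\emph{Surjectivity for $n>r$.} Let $R$ be the coordinate ring of $\widehat Z$. It is a seminormal bigraded quotient of $S$. A section $\sigma\in H^0(Z,\Theta^r(n))$ is a function on $\widehat Z\cap V'$. By (\ref{sh}) and the depth estimate, it has the following property.

\medskip
$(*)$\quad $\sigma$ is regular on $\widehat Z\cap\{s\neq0\}$ for all $m\geq1$ and all $s\in S_{mr,mn}$.
\medskip

So $\sigma$ is a function of degree one on the punctured spectrum of the finitely generated graded ring $\bigoplus_mR_{mr,mn}$. The local cohomology of this ring at the vertex vanishes in large degrees. Hence $\sigma^m\in R$ for all $m\gg0$. If $\sigma^{2m}$ and $\sigma^{3m}$ lie in $R$, then so does $\sigma^m$, by seminormality. By descending induction $\sigma\in R$, so $\sigma$ lifts to $S_{r,n}$.

\emph{Surjectivity for $n=r$.} By the previous case, $t\sigma$ and $t\sigma^2$ lie in $R$. So $(t\sigma)^2\in tR$. Since $R/tR$ is reduced on $V^+$, the function $\sigma$ is regular on $\widehat Z\cap V^+$. This gives $(*)$, and we conclude as before.
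\end{proof}

\section{Strange duality.}
\subsection{Spanning on $\p^2$.}
\begin{prop}\label{plane}
Let $d\geq3$ and $n\geq r\geq1$. Then $H^0(M(\mo(d),0),\Theta^r(n))$ is spanned by the $s_E$, where $E$ runs through any dense open substack of $\ku(r,n)$.
\end{prop}
\begin{proof}
Let $\sigma_d$ be a section. By Proposition \ref{tri} and Theorem \ref{ext}, it extends successively to sections $\sigma_k$ on $M(kD_0,0)$ for all $k\geq d$. After rescaling, the semi-invariants $f_k=\sigma_k/\theta^r$ satisfy $f_{k+1}(A\oplus(1,0,0))=f_k(A)$.

Let $\mathcal D_k\subset\bc[\Mat_n^2]^{\GL_n}$ be the span of the functions $B\mapsto\delta_B(A)$ for $A\in\Mat_k^3$. Each $f_k$ is a linear combination of the $\delta_B$. So there is a unique linear form $\varepsilon$ on $\bigcup_k\mathcal D_k$ such that
\[\varepsilon\big(B\mapsto\delta_B(A)\big)=f_k(A)\qquad\text{for }A\in\Mat_k^3.\]

Let $p$ be a noncommutative polynomial in two letters $z_1,z_2$. The usual linearization by block matrices gives a triple $A$ with $\delta_B(A)=\det p(B)$, for $B$ of every size. The span of the functions $\det p(B)$ is closed under products and contains the traces of all words. By Procesi's theorem \cite{Pr} it is the whole ring of invariants. Thus
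\begin{equation}\label{all}\textstyle\bigcup_k\mathcal D_k=\bc[\Mat_n^2]^{\GL_n}.\end{equation}
The same span is obtained from those $p$ whose commutative image is nonzero.

Take such a $p$ and any noncommutative polynomial $q$. Linearize $p\cdot(1+z^{-1}[z_1,z_2]q)$ over $\bc((z))$, by a triple of size $k\geq d$. The support of the resulting sheaf does not depend on $z$. Also $\det(1+z^{-1}[B_1,B_2]q(B))$ has a pole of order at most $\rk[B_1,B_2]$. So Lemma \ref{pole} applies with $b=0$, and $f_k$ has a pole of order at most $r$ on this triple. The coefficient of $z^{-r-1}$ gives
\[\varepsilon\Big(\det p(B)\cdot\operatorname{tr}\textstyle\bigwedge^{r+1}\big([B_1,B_2]q(B)\big)\Big)=0.\]

The traces occurring here generate the ideal $J_r$. Indeed, by reductivity every element of $J_r$ has the form $\operatorname{tr}(\bigwedge^{r+1}[B_1,B_2]\circ\Phi(B))$, where $\Phi:\Mat_n^2\to\operatorname{End}(\bigwedge^{r+1}\bc^n)$ is equivariant. By the first fundamental theorem \cite{Pr}, equivariant maps to $\operatorname{End}((\bc^n)^{\otimes(r+1)})$ are generated over the invariants by tensor products of words in $B$ composed with permutations. After projection to $\bigwedge^{r+1}\bc^n$ and polarization, $\Phi$ is therefore a combination of the maps $\bigwedge^{r+1}q(B)$ with invariant coefficients.

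So $\varepsilon$ is a linear form on $\mo(N(r,n))$. The variety $N(r,n)$ is dominated by the given open substack. On the finite-dimensional space $\mathcal D_d$, the form $\varepsilon$ is therefore a combination of evaluations at finitely many of its points $E$. This says that $\sigma_d$ is a combination of the corresponding $s_E$.
\end{proof}

\subsection{Proof for toric surfaces.}
\begin{thm}\label{main}
Let $X$ be a toric surface, $H$ any polarization, $L$ any line bundle and $n\geq r\geq1$. Then $M(L,0)$ is reduced and seminormal, and $SD_{c^r_n,L}$ is an isomorphism.
\end{thm}
\begin{proof}
Let $f\in H^0(W(r,0,n),\lambda(L))$. By Lemma \ref{W}(1), $\lambda(L)$ descends on the image of each $\ku_v^{ss}$, so $f$ restricts to these stacks. Put $\varphi=f/\prod s_{\xi_v}^{l_v}$, a regular function on $\ku^{ss}$.

\emph{A triangle for each ray.} Fix a ray $v$ of $X$, and choose coordinates as in Lemma \ref{W}(2). The divisor $L-l_v\dv x$ has coefficient $0$ at $v$, so $(\det B_1)^{l_v}\varphi$ is regular on $\ku_v^{ss}$. By Lemma \ref{W}(2) and (\ref{all}),
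\[(\det B_1)^{l_v}(\det B_2)^k\varphi\in\mathcal D_d|_{\ku^{ss}}\qquad\text{for }d\gg k\gg0.\]
Let $P_v$ be the triangle given by the divisor $l_vD_1+kD_2+(d-k-l_v)D_0$. Then
\begin{equation}\label{span}\varphi\in\operatorname{span}\{\vartheta_F\mid F\in M(P_v)\}.\end{equation}
For $d\gg k\gg0$ we have $(X,L)\leq P_v$, with the same coefficient at $v$.

\emph{The intersection.} By Proposition \ref{tri}, there is a triangle $P'$ such that all $Z_v=M(P_v)$ are lc centers of $M=M(P')$. Let $Z$ be their scheme-theoretic intersection. The closed immersion $M(L,0)\hookrightarrow M$ factors through $Z$, and it maps onto $Z$ by Lemma \ref{inter}. Since $Z$ is reduced, $M(L,0)\cong Z$. This proves the first assertion.

\emph{Surjectivity.} By Theorem \ref{ext}, $S_{r,n}$ maps onto $H^0(M(L,0),\Theta^r(n))$. By Proposition \ref{plane} and Lemma \ref{imm}, the latter space is therefore spanned by the $s_E$ with $E\in\ku^{ss}$.

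\emph{Injectivity.} The sections $s_E$, for $E\in\ku^{ss}$, define a linear map $\kappa:S_{r,n}^\vee\to\mo(\ku^{ss})$ which sends evaluation at $F$ to $\vartheta_F$. It is injective by Proposition \ref{plane}. By (\ref{span}) we have $\varphi=\kappa(\varepsilon)$ for a unique $\varepsilon$, and for every $v$ this $\varepsilon$ is a combination of evaluations at points of $Z_v$.

So $\varepsilon$ annihilates each $H^0(M,\mathcal I_{Z_v}\otimes\Theta^r(n))$. By Theorem \ref{ext}, it annihilates every section which vanishes at all points of $Z$. Hence $\varepsilon$ is a combination of evaluations at points of $Z=M(L,0)$; in particular $\varepsilon=0$ if $Z$ is empty.

Thus $f$ agrees on $\ku^{ss}$ with a linear combination of sections $s_F$, $F\in M(L,0)$. By Lemma \ref{W}(3) it equals that combination. Since $f$ was arbitrary, the $s_F$ span $H^0(W(r,0,n),\lambda(L))$.
\end{proof}

If $H^0(X,L)=0$, then $M(L,0)$ is empty, and Corollary \ref{intro2} follows.

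\begin{thebibliography}{BCHM}
\bibitem[Abe]{Abe} T. Abe, \emph{Deformation of rank 2 quasi-bundles and some strange dualities for rational surfaces}, Duke Math. J. 155 (2010).
\bibitem[AK]{AK} L. \'Alvarez-C\'onsul, A. King, \emph{A functorial construction of moduli of sheaves}, Invent. Math. 168 (2007).
\bibitem[Am]{Am} F. Ambro, \emph{Basic properties of log canonical centers}, arXiv:math/0611205.
\bibitem[BMW]{BMW} D. Bath, M. Musta\c{t}\u{a}, U. Walther, \emph{Singularities of square-free polynomials}, arXiv:2412.11309.
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[CB1]{CB1} W. Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. 126 (2001).
\bibitem[CB2]{CB2} W. Crawley-Boevey, \emph{Normality of Marsden--Weinstein reductions for representations of quivers}, Math. Ann. 325 (2003).
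\bibitem[Da]{Da} G. Danila, \emph{R\'esultats sur la conjecture de dualit\'e \'etrange sur le plan projectif}, Bull. Soc. Math. France 130 (2002).
\bibitem[DW]{DW} H. Derksen, J. Weyman, \emph{Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients}, J. Amer. Math. Soc. 13 (2000).
\bibitem[DKS]{DKS} D. Douglas, R. Kenyon, H. Shi, \emph{Dimers, webs, and local systems}, arXiv:2205.05139.
\bibitem[DL]{DL} J.-M. Dr\'ezet, J. Le Potier, \emph{Fibr\'es stables et fibr\'es exceptionnels sur $\p_2$}, Ann. Sci. \'Ec. Norm. Sup\'er. 18 (1985).
\bibitem[FLL]{FLL} C. Fraser, T. Lam, I. Le, \emph{From dimers to webs}, arXiv:1705.09424.
\bibitem[GG]{GG} W. L. Gan, V. Ginzburg, \emph{Almost-commuting variety, $\mathcal D$-modules, and Cherednik algebras}, Int. Math. Res. Pap. (2006).
\bibitem[GK]{GK} A. Goncharov, R. Kenyon, \emph{Dimers and cluster integrable systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
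\bibitem[GY]{GY} L. G\"ottsche, Y. Yuan, \emph{Generating functions for $K$-theoretic Donaldson invariants and Le Potier's strange duality}, J. Algebraic Geom. 28 (2019).
\bibitem[Ka]{Ka} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007).
\bibitem[KO]{KO} R. Kenyon, A. Okounkov, \emph{Planar dimers and Harnack curves}, Duke Math. J. 131 (2006).
\bibitem[KLS]{KLS} A. Knutson, T. Lam, D. Speyer, \emph{Positroid varieties: juggling and geometry}, Compos. Math. 149 (2013).
\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[LaP]{LaP} T. Lam, P. Pylyavskyy, \emph{Total positivity in loop groups, I: whirls and curls}, Adv. Math. 230 (2012).
\bibitem[LP]{LP} J. Le Potier, \emph{Faisceaux semi-stables de dimension 1 sur le plan projectif}, Rev. Roumaine Math. Pures Appl. 38 (1993).
\bibitem[Na]{Na} H. Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces}, Amer. Math. Soc., 1999.
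\bibitem[Pe]{Pe} J. Peng, \emph{Leafrians, Frobenius splittings, and moduli spaces over Poisson surfaces}, arXiv:2610.31619.
\bibitem[Pr]{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).
\bibitem[Us]{Us} A. Usnich, \emph{Action of the Cremona group on a noncommutative ring}, Adv. Math. 228 (2011).
\bibitem[Y1]{Y1} Y. Yuan, \emph{Strange duality on rational surfaces}, arXiv:1604.05509.
\bibitem[Y2]{Y2} Y. Yuan, \emph{Strange duality on rational surfaces II: higher rank cases}, arXiv:1703.06665.
\bibitem[Y3]{Y3} Y. Yuan, \emph{Strange duality on $\p^2$ via quiver representations}, arXiv:1807.09172.
\end{thebibliography}
\end{document}
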